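\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}
\title[Fat points in any characteristic]{Postulation of general fat point schemes of any multiplicity in $\mathbb{P}^3$, in any characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14N05; 15A72; 65D05}
\keywords{polynomial interpolation; fat point; Horace method; positive characteristic}

\begin{abstract}
Let $Y\subset\PP^3$ be a general union of fat points with arbitrary multiplicities at most $m$, over an infinite field of any characteristic. We show that $Y$ has good postulation in every degree $d\ge Cm^{4/3}(\log 2m)^c$, where $C$ and $c$ are absolute constants. In $\PP^n$ the exponent $4/3$ becomes $1+1/n$. The proof applies the Horace differential lemma along a degenerating family of monoid hypersurfaces, and it needs no computer.
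\end{abstract}

\maketitle

\section{Introduction}

Let $\KK$ be an infinite field of arbitrary characteristic and write $\PP^n=\PP^n(\KK)$. A \emph{$\mu$-point} is the subscheme defined by the $\mu$-th power of the ideal of a point. Its length is $\binom{\mu+n-1}{n}$. A \emph{general fat point scheme} is a union $Y=m_1P_1+\ldots+m_rP_r$ of such subschemes with general support, and its multiplicity is $\max m_i$. The scheme $Y$ has \emph{good postulation in degree $d$} if
$$h^0(\PP^n,\mathcal I_Y(d))=\max\Big\{0,\binom{d+n}{n}-\deg Y\Big\}.$$

Double points are settled by the Alexander--Hirschowitz theorem \cite{AHjag}. The same authors proved, in every characteristic, that general schemes of multiplicity at most $m$ have good postulation in all sufficiently large degrees \cite{AH}; their statement gives no explicit threshold. In the plane, Ro\'e \cite{roe} obtained good postulation in every degree for at least $4m^2$ points of equal multiplicity $m$.

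In $\PP^3$, where a conjecture was formulated by Laface and Ugaglia \cite{LU}, the multiplicities have been treated one at a time. Multiplicity $4$ is due to Ballico and Brambilla \cite{bb} and to Dumnicki \cite{dum}. Ballico, Brambilla, Caruso and Sala \cite{bbcs} proved good postulation for multiplicity at most $5$ and $d\ge 11$. They work in characteristic $0$, with the help of a computer, and they leave positive characteristic open. Higher multiplicities at a small number of points are studied in \cite{bdp,gal}. Recent work of OpenAI, presented by Ito in \cite{ito}, shows that the Seshadri constant of $r\ge3^n$ generic points of $\PP^n$ is maximal in every characteristic. This is an asymptotic statement about equal multiplicities, and it does not determine the postulation in a given degree.

We treat all multiplicities and all characteristics together.

\begin{theorem}\label{main}
For every $n\ge2$ there are constants $C$ and $c$, depending only on $n$, with the following property. Let $\KK$ be an infinite field of any characteristic, and let $Y\subset\PP^n$ be a general union of any number of fat points with arbitrary multiplicities at most $m$. Then $Y$ has good postulation in every degree
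$$d\ \ge\ C\,m^{1+1/n}(\log 2m)^{c}.$$
In particular, in $\PP^3$ this holds for $d\ge Cm^{4/3}(\log 2m)^c$.
\end{theorem}

Two ideas in the proof come from \cite{AH}. One is the Horace differential lemma. The other is to split the divisor used in the Horace method, so that some points whose multiplicity has been lowered become general again. The use of degenerations to spaces of monomials follows \cite{DJ}, and long thin simplices of monomials are also the target of the degenerations in \cite{ito}. Our contribution is to carry out the splitting on such a thin simplex, along monoid hypersurfaces, where it costs very little. The argument runs as follows.
\begin{itemize}
\item[a)] We compute the trace and the residual of a monomial space with respect to a monoid (Lemma \ref{monoid}). No Wronskian is involved, so the characteristic plays no role.
\item[b)] On a thin simplex we apply the Horace method while hyperplanes split off from the monoid. This produces many general points of each of the multiplicities $1,2,4,\ldots$ (Claim \ref{stock}).
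\item[c)] With these points the Horace method can be continued down to the vertex of the simplex (Claim \ref{sweep}).
\item[d)] We degenerate the polynomials of degree at most $d$ to a thin simplex, again by means of monoids (Section \ref{final}).
\end{itemize}
Section \ref{fur} contains two consequences and a comment on the size of the bound.

\section{Preliminaries}

Good postulation is an open condition on the support, and the $\KK$-points of $(\PP^n)^r$ are Zariski dense. Hence we may assume that $\KK$ is algebraically closed. We write $a_+=\max\{a,0\}$ and $[\mu]=\{1,\ldots,\mu\}$.

We work in $\mathbb A^n$ with coordinates $t,y_1,\ldots,y_{n-1}$. Let $V$ be a finite-dimensional space of rational functions and let $M$ be a list of multiplicities. We say that $M$ \emph{kills} $V$ if no non-zero element of $V$ vanishes on a general fat point scheme with multiplicities $M$. We call $V$ \emph{$m$-good} if it is killed by every list with entries at most $m$ whose scheme has degree at least $\dim V$. By adding simple points, one sees that a general scheme of multiplicity at most $m$ and of smaller degree then imposes independent conditions on $V$.

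Suppose that a family of spaces $V_s$ has a basis which depends rationally on $s$, is regular along $s=0$, and there becomes a basis of $V_0$. We then say that $V_s$ \emph{tends to} $V_0$. By semicontinuity, a list which kills $V_0$ kills $V_s$ for general $s$.

\subsection{Profiles and monoids}
A \emph{profile in dimension $n$} is a finitely supported function $f:\NN^{n-1}\to\NN$ which is non-increasing in each variable. Let $P_a\subset\KK[t]$ be the space of polynomials of degree less than $a$. We set
$$V(f)=\bigoplus_u y_1^{u_1}\cdots y_{n-1}^{u_{n-1}}P_{f(u)},\qquad |f|=\sum_u f(u)=\dim V(f).$$
The polynomials of degree at most $d$ correspond to $f(u)=(d+1-|u|)_+$.

\begin{remark}\label{zoom}
Let $h_u(t)$ be non-zero rational functions. A list which kills $V(f)$ also kills $\bigoplus_u y_1^{u_1}\cdots y_{n-1}^{u_{n-1}}h_uP_{f(u)}$. Indeed, after the substitution $t\mapsto t_0+st$ with $t_0$ general, the latter space tends to $V(f)$.
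\end{remark}

For $n\ge2$ put $y=y_1$ and $z=(y_2,\ldots,y_{n-1})$, and write $u=(b,v)$ accordingly. Given $j\ge0$, distinct $q_1,\ldots,q_j\in\KK$ and non-zero $\varepsilon_1,\ldots,\varepsilon_j\in\KK$, set
$$\psi=\sum_{l=1}^j\frac{\varepsilon_l}{t-q_l},\qquad g=\prod_{l=1}^j(t-q_l),\qquad \eta=y-\psi .$$
We call the hypersurface $G=\{g\eta=0\}$ a \emph{$j$-monoid}, and we use $(t,z)$ as coordinates on it. The $0$-monoid is the hyperplane $y=0$. We define profiles in dimensions $n$ and $n-1$ by
$$R_jf(b,v)=\big(f(b+1,v)-j\big)_+,\qquad T_jf(v)=f(0,v)+\sum_{b\ge1}\min\{j,f(b,v)\}.$$
Note that $|f|=|R_jf|+|T_jf|$.

\begin{lemma}\label{monoid}
Let $f$ be a profile and $G$ a $j$-monoid.
\begin{enumerate}
\item[(a)] The elements of $V(f)$ vanishing on $G$ form the space $g\eta\, V(R_jf)$.
\item[(b)] Fix the $q_l$ and put $\varepsilon_l=s^{e_l}$, where $0<e_1<\ldots<e_j$ increase fast enough. Then $V(f)|_G$ tends to $\bigoplus_v z^vh_vP_{T_jf(v)}$ for some non-zero $h_v\in\KK(t)$.
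\end{enumerate}
In particular, a list which kills $V(T_jf)$ kills $V(f)|_G$ for general $G$.
\end{lemma}

\begin{proof}
(a) The polynomial $\varphi=g\psi$ is prime to $g$ and has degree less than $j$. By Gauss's lemma, a polynomial vanishing on $G$ has the form $F=(gy-\varphi)F'$ with $F'$ a polynomial. Fix $v$, and let $F_b,F'_b\in\KK[t]$ be the coefficients of $y^bz^v$. Then
$$F_0=-\varphi F'_0,\qquad F_{b+1}=gF'_b-\varphi F'_{b+1}.$$
Since $f$ is non-increasing, the inequalities $\deg(gF'_b)<f(b+1,v)$ for all $b$ imply $\deg F_b<f(b,v)$ for all $b$. The converse follows by descending induction on $b$.

(b) We have $V(f)|_G=\bigoplus_v z^vU_v$ with $U_v=\sum_b\psi^bP_{f(b,v)}$, and $\dim U_v=T_jf(v)$ by (a). Fix $v$. The elements of $U_v$ have degree less than $f(0,v)$, and their finite poles are among the $q_l$. Moreover $U_v$ contains $P_{f(0,v)}$. So $U_v$ is determined by the space $\Pi$ of the principal parts of its elements at $q_1,\ldots,q_j$. Put
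$$p_l=\#\{b\ge1: f(b,v)\ge l\},$$
so that $\dim\Pi=p_1+\ldots+p_j$.

Fix $i\le j$ and $1\le b\le p_i$. Then $\psi^aP_i\subset U_v$ for $1\le a\le b$. Consider the map which sends $(F_1,\ldots,F_b)\in P_i^{\oplus b}$ to the principal parts of $\sum\psi^aF_a$ at $q_1,\ldots,q_i$. Its matrix is square, with entries polynomial in the $\varepsilon_l$. It is block triangular with respect to the order of the pole, and the $a$-th diagonal block is $F_a\mapsto(\varepsilon_l^aF_a(q_l))_{l\le i}$. Thus its determinant is a non-zero monomial in $\varepsilon_1,\ldots,\varepsilon_i$.

It follows that some $\sum\psi^aF_a$ has principal part $0$ at $q_1,\ldots,q_{i-1}$ and $(t-q_i)^{-b}$ at $q_i$, where the $F_a$ have coefficients in
$$\KK[\varepsilon_1^{\pm1},\ldots,\varepsilon_i^{\pm1},\varepsilon_{i+1},\ldots,\varepsilon_j].$$
For $l>i$ its principal part at $q_l$ is divisible by $\varepsilon_l$ over this ring, because the pole disappears when $\varepsilon_l=0$. So this principal part tends to $0$ if $e_{i+1}/e_i$ is large enough.

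Hence the limit of $\Pi$ in the Grassmannian contains $(t-q_i)^{-b}$ for all $i$ and all $1\le b\le p_i$. By dimension it is their span. Therefore $U_v$ tends to $h_vP_{T_jf(v)}$ with $h_v=\prod(t-q_l)^{-p_l}$.

The last assertion follows from (b) and Remark \ref{zoom}.
\end{proof}

\begin{lemma}\label{thin}
Let $f'(b,v)=T_j(R_j^bf)(v)$, where $R_j^b$ is the $b$-th iterate of $R_j$. Then $f'$ is a profile, and if $V(f')$ is $m$-good, so is $V(f)$.
\end{lemma}

\begin{proof}
The first assertion holds because $R_jf\le f$ and the operators $R_j$, $T_j$ are monotone. Use $(t,\eta,z)$ as coordinates and substitute $\eta\mapsto s\eta$. By Lemma \ref{monoid}(a), the space $V(f)$ tends to $\bigoplus_b\eta^bg^b\,V(R_j^bf)|_G$. Now apply Lemma \ref{monoid}(b) to all the summands at once, and then Remark \ref{zoom}.
\end{proof}

We compare profiles with simplices. We say that $f$ has \emph{slopes} $k_1,\ldots,k_{n-1}>0$ and \emph{bounds} $(N',N)$ if
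$$N'-\sum k_iu_i\ \le\ f(u)\ \le\ \Big(N-\sum k_iu_i\Big)_+\qquad\text{for all }u.$$
We say that $f$ has \emph{type $(k,w,e)$}, where $k$ is a positive integer and $w,e\ge0$ are real, if all the slopes equal $k$ and the bounds are $(k(w-e),kw)$.

\begin{lemma}\label{types}
Let $f$ have slopes $k_1,\ldots,k_{n-1}$ and bounds $(N',N)$. Put $\lambda=1+j/k_1$.
\begin{enumerate}
\item[(a)] $R_jf$ has the same slopes and bounds $(N'-\lambda k_1,\,N-\lambda k_1)$.
\item[(b)] $T_jf$ has slopes $\lambda k_2,\ldots,\lambda k_{n-1}$ and bounds $(\lambda(N'-\lambda k_1),\,\lambda N)$.
\end{enumerate}
In particular, if $f$ has type $(k,w,e)$ with $w\ge\lambda$, then $R_jf$ has type $(k,w-\lambda,e)$ and $T_jf$ has type $(k+j,w,e+\lambda)$. Moreover, a profile of type $(k,w,e)$ in dimension $n\ge1$ satisfies
\begin{equation}\label{size}
\frac{k(w-e)_+^n}{n!}\le|f|\le\frac{k(w+n)^n}{n!}.
\end{equation}
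\end{lemma}

\begin{proof}
Part (a) holds because $k_1+j=\lambda k_1$.

For (b), fix $v$, and let $x'$ and $x$ be the values of $N'-\sum k_iu_i$ and $N-\sum k_iu_i$ at $u=(0,v)$. At most $x_+/k_1$ integers $b\ge1$ satisfy $f(b,v)>0$, so $T_jf(v)\le\lambda x_+$. At least $(x'-j)/k_1-1=(x'-\lambda k_1)/k_1$ of them satisfy $f(b,v)\ge j$, so
$$T_jf(v)\ge x'+j(x'-\lambda k_1)/k_1\ge\lambda(x'-\lambda k_1).$$

Finally, for $x\ge0$ a comparison with integrals gives
$$\frac{x^n}{n!}\le\sum_{u\in\NN^{n-1}}(x-|u|)_+\le\frac{(x+n)^n}{n!},$$
which proves \eqref{size}.
\end{proof}

\subsection{Configurations}
Fix $n\ge 2$, and let $\ell(a)=\binom{a+n-2}{n-1}$ be the length of an $a$-point of a monoid. For $1\le a\le m$ we have
\begin{equation}\label{ell}
\ell(a)\le m^{n-1},\qquad \ell(a-1)\le\Big(1-\frac1m\Big)\ell(a),\qquad \ell(a+1)\le n\,\ell(a).
\end{equation}

Let $p$ be a point of a monoid $G$. Put $\xi=(t-t(p),z-z(p))$, so that $(\xi,\eta)$ are local coordinates at $p$. For a finite set $A$ of positive integers, let $Z_A$ be the scheme at $p$ whose ideal is generated by the monomials
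$$\xi^\alpha\eta^i\qquad\text{with}\qquad i\ge\#\{a\in A:a>|\alpha|\}.$$
The elements of $A$ are the multiplicities of its \emph{layers}, and its length is $\sum_{a\in A}\ell(a)$. Its trace on $G$ is a point of multiplicity $\max A$, and its residual is $Z_{A\setminus\{\max A\}}$. The scheme $Z_{[\mu]}$ is the $\mu$-point of $\mathbb A^n$ at $p$.

A \emph{configuration} $\sigma=(f,j,\cA,M)$ consists of a profile $f$, an integer $j\ge0$, a list $\cA$ of finite sets of positive integers, and a list $M$ of multiplicities. Empty sets in $\cA$ are discarded. The scheme of $\sigma$ is the union of the $Z_A$, $A\in\cA$, at general points of a general $j$-monoid, and of general fat points of $\mathbb A^n$ with multiplicities $M$. The latter are the \emph{free points}.

As in \cite{AH}, we call $\sigma$ \emph{winning} if no non-zero element of $V(f)$ vanishes on its scheme. By semicontinuity it suffices to check this for one monoid and one choice of the points. The \emph{room} of $\sigma$ is
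$$|T_jf|-\sum_{A\in\cA}\ell(\max A).$$
We call $\sigma$ \emph{$m$-admissible} if all its layers and free points have multiplicity at most $m$, its room is non-negative, and its scheme has degree at least $|f|$.

The next statement is a case of the Horace differential lemma of \cite{AH}. We include the proof to make clear that it holds in every characteristic.

\begin{lemma}[Alexander--Hirschowitz]\label{horace}
Let $\sigma=(f,j,\cA,M)$ be $m$-admissible and assume that $V(T_jf)$ is $m$-good. Choose free points of multiplicities $\mu_1,\ldots,\mu_h$ and integers $1\le a_i\le\mu_i$ such that $\sum\ell(a_i)$ equals the room of $\sigma$. Let $\sigma'=(R_jf,j,\cA',M')$, where $\cA'$ consists of the sets $A\setminus\{\max A\}$ for $A\in\cA$ and of the sets $[\mu_i]\setminus\{a_i\}$, and $M'$ lists the other free points. If $\sigma'$ is winning, so is $\sigma$.
\end{lemma}

\begin{proof}
Take $G$, points $p_1,\ldots,p_h\in G$ and the supports of all the other schemes to be general. Choose positive integers $r,r_i$ with $r_i(\mu_i-a_i+1)=r$ for all $i$. In the coordinates at $p_i$, put the $i$-th chosen point at $\xi=0$, $\eta=s^{r_i}$. If $\sigma$ is not winning, some $F\in V(f)\otimes\KK[s]$, not divisible by $s$, satisfies all the conditions over $\KK(s)$.

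At $p_i$ write $F=\sum\xi^\alpha F_\alpha(\eta)$. For $|\alpha|<\mu_i$ we have
$$F_\alpha=(\eta-s^{r_i})^{\mu_i-|\alpha|}Q_\alpha,\qquad Q_\alpha\in\KK[s,\eta].$$
So $s^r$ divides $F_\alpha(0)$ when $|\alpha|<a_i$. Thus, modulo $s^r$, the restriction $F|_G$ vanishes on the traces of the $Z_A$ and on the points $a_ip_i$ of $G$. These have total length $|T_jf|$, so they kill $V(f)|_G$ by Lemma \ref{monoid}. Hence $s^r$ divides $F|_G$.

If $a_i\le|\alpha|<\mu_i$, then $r_i(\mu_i-|\alpha|)<r$, and so $Q_\alpha$ vanishes at $s=\eta=0$. Let $\bar F\ne0$ be the value of $F$ at $s=0$. By Lemma \ref{monoid}(a) we have $\bar F=g\eta F'$ with $F'\in V(R_jf)$. We have just seen that the coefficient of $\xi^\alpha$ in $gF'$ is divisible by $\eta^{\mu_i-|\alpha|-1}$ for $|\alpha|<a_i$, and by $\eta^{\mu_i-|\alpha|}$ for $a_i\le|\alpha|<\mu_i$. Since $g$ is a unit along $G$, this says that $F'$ vanishes on $Z_{[\mu_i]\setminus\{a_i\}}$. It also vanishes on the residuals of the $Z_A$ and on the other free points. So $\sigma'$ is not winning.
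\end{proof}

The following lemma is the version for monoids of the freeing of points in \cite[Section 6]{AH}.

\begin{lemma}\label{release}
Let $j\ge1$.
\begin{enumerate}
\item[(a)] If $(f,j-1,\cA,M)$ is winning, so is $(f,j,\cA,M)$.
\item[(b)] If $(f,j-1,\cA,M\cup\{\mu\})$ is winning, so is $(f,j,\cA\cup\{[\mu]\},M)$.
\end{enumerate}
In case (b) we say that a $\mu$-point is \emph{released}.
\end{lemma}

\begin{proof}
Let $y=\psi'$ be a general $(j-1)$-monoid and let $(q,y_0,z_0)$ be a general point of $\mathbb A^n$. Consider the $j$-monoids $y=\psi'+s/(t-q)$. Keep fixed the free points $M$ and the coordinates $(t,z)$ of the supports of the $Z_A$, $A\in\cA$. The corresponding conditions are regular at $s=0$, which proves (a).

For (b) put $\theta=y_0-\psi'(q)\neq0$. The point $\big(q+s/\theta,\ \psi'(q+s/\theta)+\theta,\ z_0\big)$ lies on the $j$-monoid and tends to $(q,y_0,z_0)$. We place the $\mu$-point $Z_{[\mu]}$ there and conclude by semicontinuity.
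\end{proof}

\section{The proof for thin simplices}\label{core}

In this section we prove the following statement, by induction on $n$.

\begin{proposition}\label{prop}
For every $n\ge1$ there is an integer $c_n$, independent of $\KK$, with the following property. Let $m$ be a power of $2$, let $x\ge2$ be an integer, and let $f$ be a profile in dimension $n$ of type $(k,w,e)$. If
$$k\ge8m,\qquad x\ge\max\{e,\log_2m\},\qquad w\ge m\,x^{c_n},$$
then $V(f)$ is $m$-good.
\end{proposition}

For $n=1$ this is Hermite interpolation in one variable. From now on $n\ge2$, and we assume the proposition in dimension $n-1$.

We first describe the basic \emph{step at level $m$}. Let $\sigma=(f,j,\cA,M)$ be $m$-admissible, with $f$ of type $(k,w,e)$, and put $\rho=\lfloor k/8m\rfloor$. Some of the free points may be declared \emph{reserved}.

We take the unreserved free points one after another, in non-increasing order of multiplicity. To a point of multiplicity $\mu$ we assign the largest $a\le\mu$ such that $\ell(a)$ fits in the room still available. We call the point \emph{whole} if $a=\mu$ and \emph{sliced} otherwise. When the room is used up we stop and apply Lemma \ref{horace}. After that we apply Lemma \ref{release} at most $\min\{\rho,j\}$ times, in any way we like. If the resulting configuration is winning, so is $\sigma$.

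\begin{claim}\label{step}
There is a positive integer $\gamma$, depending only on $n$, such that the following holds. Assume that $m$ is a power of $2$, that
$$k\ge8m,\qquad X\ge\max\{2,\ e+1+j/k,\ \log_2m\},\qquad w\ge mX^\gamma,$$
and that at most $kX$ points are reserved. Then the step can be performed. The new configuration is $m$-admissible, its profile has type $(k,w-1-j/k,e)$, and its room is at least $\rho\,\ell(m)$. Moreover $|T_jf|\ge\rho\,\ell(m)$.
\end{claim}

\begin{proof}
If $\gamma\ge c_{n-1}$, then $V(T_jf)$ is $m$-good by Lemma \ref{types} and the inductive hypothesis. Put $\tau=|T_jf|$ and $\tau'=|T_{j'}R_jf|$, where $j'\ge j-\rho$ is the new value of $j$. Since $X\ge2$, by enlarging $\gamma$ we can make $w/(mX)$ exceed any given constant depending on $n$. Then Lemma \ref{types} gives
$$|f|\ge\frac{k(w/2)^n}{n!},\qquad \frac{k(w/2)^{n-1}}{(n-1)!}\le\tau\le kX(2w)^{n-1},$$
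$$\frac{\tau'}{\tau}\ge\Big(1-\frac1{8m}\Big)\Big(\frac{w-2X}{w+n}\Big)^{n-1}.$$
Using also $1\le\rho\le k/8m$, we obtain for large $\gamma$
\begin{align}
|f|&\ge3m\tau+kXm^n,\label{i1}\\
\tau&\ge2m(\rho+n^2X)\,\ell(m),\label{i2}\\
\tau'&\ge\Big(1-\frac1{2m}\Big)\tau.\label{i3}
\end{align}

At most $n^2X$ points are sliced. Indeed, when the first one is reached the available room is less than $\ell(m)\le2^{(n-1)X}$. By \eqref{ell} and the maximality of $a$, each sliced point multiplies the available room by a factor less than $1-1/n<2^{-1/n}$.

Next we check that the points do not run out. The schemes $Z_A$ have total length at most $m\tau$, and the reserved points have total length at most $kXm^n$. By \eqref{i1} the unreserved points have total length at least $2m\tau$. A $\mu$-point has length at most $m\,\ell(\mu)$, so the sum of $\ell(\mu)$ over the unreserved points is at least $2\tau$. By \eqref{i2} the sliced points contribute at most $\tau$ to this sum. Hence the room does get used up.

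The step lowers both $|f|$ and the degree of the scheme by $\tau$. By \eqref{ell}, the new sum of the numbers $\ell(\max A)$ is at most $(1-1/m)\tau+n^2X\ell(m)$. By \eqref{i3} and \eqref{i2}, the new room is at least
$$\frac{\tau}{2m}-n^2X\ell(m)\ge\rho\,\ell(m).$$
The type is given by Lemma \ref{types}, and the last assertion follows from \eqref{i2}.
\end{proof}

Now fix $m,x,k,e$ as in Proposition \ref{prop}, and put
$$B=(x+1)^\gamma,\qquad L=k\,(8B+2n+2)^n.$$
We call a configuration \emph{stocked} if, for every $\nu\in\{1,2,4,\ldots\}$ which is smaller than the multiplicity of some free point, there are at least $L$ free $\nu$-points.

\begin{claim}\label{sweep}
Let $\mu\le m$ be a power of $2$. Let $\sigma=(f,0,\cA,M)$ be $\mu$-admissible and stocked, with $f$ of type $(k,w,e)$ and $w\ge4\mu B$. Then $\sigma$ is winning.
\end{claim}

\begin{proof}
We use induction on $\mu$. If $\mu=1$, the scheme consists of at most $|T_0f|=\dim V(f)|_G$ general points of $G$, which impose independent conditions, and of general points of $\mathbb A^n$. Its degree is at least $|f|$, so $\sigma$ is winning.

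Let $\mu\ge2$. We perform steps at level $\mu$ with no reserved points. Claim \ref{step} allows this, with $X=x+1$, as long as $w\ge\mu B$. Each step lowers $w$ by $1$. The configuration remains stocked, because a $\nu$-point is taken only when no larger free point is left. We stop when $4\mu B\le w<4\mu B+1$.

If free points of multiplicity greater than $\mu/2$ remain, we delete them; it suffices to show that the smaller configuration is winning. In this case there are at least $L$ free $(\mu/2)$-points. By \eqref{size} their total length is at least
$$\frac{L(\mu/2)^n}{n!}\ge\frac{k(4\mu B+1+n)^n}{n!}\ge|f|.$$
So the configuration is still $\mu$-admissible and stocked.

Now we perform $\mu$ more steps. All the schemes which were supported on $G$ before these steps disappear, and the new ones come from points of multiplicity at most $\mu/2$. Thus we reach a stocked $(\mu/2)$-admissible configuration with $w\ge4\mu B-\mu\ge2\mu B$. It is winning by induction.
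\end{proof}

It remains to produce a stocked configuration. We may assume $m\ge2$. Put
$$\rho=\Big\lfloor\frac k{8m}\Big\rfloor,\qquad S=\Big\lceil\frac L\rho\Big\rceil+2m,\qquad J=\rho S\log_2m,\qquad X=x+1+\frac{2xL}k .$$
The number $X$ is a polynomial in $x$ which depends only on $n$. So we can choose $c_n$ such that
\begin{equation}\label{cn}
x^{c_n}\ge16X^2+4X^\gamma\qquad\text{for all }x\ge2 .
\end{equation}

\begin{claim}\label{stock}
Let $f$ have type $(k,w,e)$ with $w\ge mx^{c_n}$, and let $\sigma=(f,J,\emptyset,M)$ be $m$-admissible. Then a sequence of steps at level $m$ leads from $\sigma$ to a stocked $m$-admissible configuration with $j=0$, whose profile has type $(k,w',e)$ with $w'\ge4mB$.
\end{claim}

\begin{proof}
For $\nu=1,2,4,\ldots,m/2$, in this order, we perform a \emph{phase} of $S$ steps. In each step we apply Lemma \ref{release} exactly $\rho$ times, so that $j=0$ at the end. During phase $\nu$ we release a $\nu$-point whenever the list $\cA$ contains the set $[\nu]$; otherwise we use part (a) of the lemma. The reserved points are the released ones.

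Let us check that these steps are allowed. We have $\rho S\le L+\rho+2m\rho\le2L$, so $J\le2xL$. Thus $e+1+j/k\le X$ throughout, and at most $J\le kX$ points are reserved. Since $\rho\ge k/16m$, the number of steps is $J/\rho\le16mX$. Each of them lowers $w$ by at most $X$. By \eqref{cn} we always have $w\ge4mX^\gamma\ge4mB$. So Claim \ref{step} applies to every step. It also shows that each step starts with room at least $\rho\,\ell(m)$. Hence each step takes at least $\rho$ whole points.

Suppose that at the end some free point has multiplicity greater than $\nu$. We must show that at least $L$ points were released in phase $\nu$. Number the steps of this phase from $1$ to $S$, and let $\mu(i)$ be the largest multiplicity of an unreserved free point just before step $i$. The sequence $\mu(i)$ is non-increasing.

We have $\mu(S-m+1)>\nu$. This is clear if the free point in question is unreserved. If it is reserved, it was released in a later phase. It then comes from a point of multiplicity greater than $\nu$ which was taken fewer than $m$ steps before the release, and which was therefore still free and unreserved before step $S-m+1$.

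For $1\le i\le S-m+1$ put
$$\delta(i)=i+\mu(i)-1-\nu .$$
Then $i\le\delta(i)\le S$. Moreover $\delta(i+1)\le\delta(i)+1$, with equality exactly when $\mu(i+1)=\mu(i)$. In the case of equality, step $i$ takes at least $\rho$ whole points of multiplicity $\mu(i)$. Their sets are $[\mu(i)-1]$ at step $i$, and they become $[\nu]$ at step $\delta(i)$. So $\rho$ points are released at step $\delta(i)$.

Finally $\delta(S-m+1)-\delta(1)\ge S-2m$. For every integer $h$ with $\delta(1)\le h<\delta(S-m+1)$ there is an index $i$ with $\delta(i)=h$ and $\delta(i+1)=h+1$. Therefore at least $\rho(S-2m)\ge L$ points are released in phase $\nu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
The case $m=1$ is trivial. Let $m\ge2$, and let $M$ be a list of multiplicities at most $m$ whose scheme has degree at least $|f|$. Then $(f,J,\emptyset,M)$ is $m$-admissible. It is winning by Claim \ref{stock} and by Claim \ref{sweep} with $\mu=m$. This means that $M$ kills $V(f)$.
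\end{proof}

\section{The proof of Theorem \ref{main}}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
At the cost of changing $C$, we may assume that $m$ is a power of $2$. We have to show that $V(f_0)$ is $m$-good, where $f_0(u)=(d+1-|u|)_+$. This profile has all slopes equal to $1$ and bounds $(d+1,d+1)$. Put $\lambda=\lceil(8m)^{1/n}\rceil$.

Suppose that $f$ has integer slopes $k_1,\ldots,k_{n-1}$ and bounds $(N',N)$, and apply Lemma \ref{thin} with $j=(\lambda-1)k_1$. By Lemma \ref{types}, the profile $f'$ has slopes $\lambda^2k_1,\lambda k_2,\ldots,\lambda k_{n-1}$ and bounds $(\lambda N'-\lambda^2k_1,\lambda N)$.

Starting from $f_0$, we do this $n-1$ times, with $y_i$ in the role of $y$ the $i$-th time. Just before that time the $i$-th slope is $\lambda^{i-1}$. By induction, just after it the two bounds differ by $i\lambda^{i+1}$. At the end all the slopes equal $\lambda^n$ and the upper bound is $\lambda^{n-1}(d+1)$. So we obtain a profile $f$ of type
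$$\Big(\lambda^n,\ \frac{d+1}\lambda,\ n-1\Big),$$
and $V(f_0)$ is $m$-good if $V(f)$ is.

Since $\lambda^n\ge8m$, Proposition \ref{prop} applies with $x=n+\log_2m$ as soon as
$$d+1\ \ge\ \lceil(8m)^{1/n}\rceil\; m\,(n+\log_2m)^{c_n}.$$
This is a bound of the required form, with $c=c_n$.
\end{proof}

\section{Further remarks}\label{fur}

The constants in Theorem \ref{main} are effective, but they are large, and for $m=5$ they do not give the threshold $11$ of \cite{bbcs}. However, they do not depend on the field. This allows us to carry that threshold to almost every characteristic.

\begin{corollary}
There is a finite set of primes such that, over any infinite field whose characteristic is not in this set, every general fat point scheme of multiplicity at most $5$ in $\PP^3$ has good postulation in every degree $d\ge11$.
\end{corollary}

\begin{proof}
Theorem \ref{main} leaves finitely many degrees $d$, the same for all fields. In each of them it suffices to consider the finitely many lists of multiplicities whose scheme has degree less than $\binom{d+3}3+35$. Simple points may be ignored. By \cite[Theorem 1]{bbcs}, good postulation holds for these lists in characteristic $0$. So some maximal minor of each interpolation matrix, written in terms of Taylor coefficients, is a non-zero integer polynomial in the coordinates of the points. It remains non-zero modulo all but finitely many primes.
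\end{proof}

The second consequence concerns all degrees at once. For $n=2$ and large $m$ it lowers the number $4m^2$ of \cite{roe} to an almost linear function of $m$.

\begin{corollary}
For every $n\ge2$ there are constants $C'$ and $c'$ such that, in any characteristic, a general union of $r\ge C'm(\log2m)^{c'}$ points of multiplicity $m$ in $\PP^n$ has good postulation in every degree.
\end{corollary}

\begin{proof}
Let $d_0$ be the least degree allowed by Theorem \ref{main}. For suitable $C'$ and $c'=nc$, the scheme has degree at least $rm^n/n!\ge\binom{d_0+n}n$. So it lies on no hypersurface of degree $d_0$, and hence on none of lower degree. The degrees $d\ge d_0$ are covered by the theorem.
\end{proof}

\begin{remark}
For $m\ge2$, two $m$-points fail to have good postulation in degree $2m-2$, so the true threshold is at least linear in $m$. We expect it to be linear in every characteristic, but we have not proved this. Each of our steps uses at least one point, and about $m$ steps are needed to lower a multiplicity from $m$ to $1$. The argument therefore needs about $m$ points or more, which corresponds to the exponent $1+1/n$.
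\end{remark}

\end{document}
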